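\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sr}{\mathsf{b}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic stability of dark--bright solitons to one dimensional Gross--Pitaevskii systems}
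\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that dark--bright solitons of the one dimensional defocusing Gross--Pitaevskii system are asymptotically stable in the energy space, in two regimes. In the first, the bright mass and the nonzero speed are arbitrary and the couplings are close to those of the integrable Manakov system. There, asymptotic stability holds if and only if the system is \emph{not} the Manakov system. In the second, the couplings are arbitrary apart from the Manakov values, the bright mass is small, and at most finitely many speeds are excluded. The proof combines a virial estimate, a compactness argument at each time frequency, and an exact computation of the sound emitted by an oscillation of the soliton.
\end{abstract}

\noindent{\em Keywords:} Gross--Pitaevskii system, Manakov system, dark--bright solitons, asymptotic stability, virial estimates, Fermi golden rule.

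\section{Introduction}

This paper is concerned with the long--time dynamics of the Gross--Pitaevskii system
\begin{equation}\label{GPS}
\begin{cases}
i\partial_t\Psi+\partial_{xx}\Psi+(1-|\Psi|^2-\alpha|\Phi|^2)\Psi=0, &(x,t)\in\R^2,\\
i\partial_t\Phi+\partial_{xx}\Phi+(\alpha-\alpha|\Psi|^2-\beta|\Phi|^2)\Phi=0, &(x,t)\in\R^2,
\end{cases}
\end{equation}
where $\alpha>0$, $\beta\geq0$, and $|\Psi|\to1$, $\Phi\to0$ as $|x|\to\infty$. Up to complex conjugation and a time--dependent phase in $\Phi$, this is the system studied in \cite{LM}. It models binary Bose--Einstein condensates, which are called miscible when $\alpha^2\leq\beta$. The case $\beta=0$ is the Gross--Clark system, and the case $\alpha=\beta=1$ is the integrable Manakov system.

A \emph{dark--bright soliton} is a solution of the form
\begin{equation}\label{ansatz}
\Psi=u(x-ct),\qquad \Phi=e^{i(cx/2+(\mu-c^2/4)t)}v(x-ct),
\end{equation}
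in which a dip of $|u|$ traps a bump $v$. Such waves have been observed in rubidium condensates \cite{Becker}, where the three scattering lengths differ by a few percent. The couplings in these experiments are therefore close to $(1,1)$ but different from it, and the bright component need not be small.

For the Manakov system the solitons are explicit \cite{SK,BA}, and large--time asymptotics for localized data have been obtained by Riemann--Hilbert methods \cite{GZW}. For $\beta=0$, solitons were constructed in \cite{Maris,Alhelou}. L\'opez--Mart\'inez \cite{LM} obtained them in the miscible regime by constrained minimization, and left their orbital stability as an open problem. Kowalczyk, Mederski and Miranda \cite{KMeMi} then solved the Cauchy problem and proved the orbital stability of the waves with $v=0$. They again list the case $v\neq0$ as open. Internal oscillations of dark--bright solitons have been studied formally and numerically \cite{AC}.

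Much more is known for a single equation. Dark solitons are asymptotically stable in the energy space, by results of B\'ethuel, Gravejat and Smets \cite{BGS15,GS}; see also \cite{Berth,HM}. To our knowledge, there is no result of this kind for dark--bright solitons. Two features of the system stand in the way. The bright component can oscillate inside the dark one. Moreover, bright waves, unlike sound waves, can travel at the speed of the soliton and so need not leave it.

Our main result is a dichotomy. Take any Manakov soliton with $c\neq0$, of any size, and continue it to nearby couplings. Then \emph{the soliton is asymptotically stable in the energy space if and only if $(\alpha,\beta)\neq(1,1)$}. The size of the neighborhood of $(1,1)$ depends on the soliton. We also prove asymptotic stability for every $(\alpha,\beta)\neq(1,1)$ when the bright mass is small, at all nonzero subsonic speeds if $\alpha<3$ and at all but finitely many otherwise. Both results include orbital stability, and neither has a spectral hypothesis.

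Our approach has two parts. We first show that an energetically stable soliton is asymptotically stable unless its linearization has an oscillation that emits no radiation. The virial estimate used here builds on Kowalczyk, Martel and Mu\~noz \cite{KMM} and Martel \cite{Martel}, written in hydrodynamic variables as in \cite{BGS15,HM}. The idea of closing a virial estimate by a linear spectral estimate comes from the virial--Kato method of Cuccagna, Maeda and their coauthors \cite{BCDM,CDM}. We replace their resolvent bounds by a compactness argument, which tolerates resonances as long as they radiate.

We then exclude the non--radiating oscillations. Every Manakov soliton has exactly one, at the threshold of the bright waves. Using binary Darboux transformations \cite{MS}, we compute in closed form the two sound waves that this oscillation emits when the couplings are perturbed. It turns out that no perturbation of $(\alpha,\beta)$ cancels both. That a non--integrable perturbation can restore asymptotic stability is known for the focusing scalar equation \cite{Martel,Rialland}. There the perturbation must have a favorable sign to avoid an internal mode, whereas here the emission of sound makes every direction work.

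Section~\ref{sec:statements} contains the statements. Sections~\ref{sec:basics} and~\ref{sec:virial} treat modulation and the virial estimate, and Section~\ref{sec:compactness} proves the stability criterion. Section~\ref{sec:manakov} studies the Manakov solitons. The main results are proved in Section~\ref{sec:proof}, and the Appendix shows that asymptotic stability fails for the Manakov system.

\medskip
\noindent{\bf Notation:} Primes denote $x$--derivatives of functions and gradients of functionals. Perturbations are written $f=(f_1,f_2,g)$, with $f_1,f_2$ real and $g$ complex, and $\langle\cdot,\cdot\rangle$ is the real $L^2$ product. In spectral problems we identify $g$ with $(\Re g,\Im g)$, complexify the four real components, and extend $\langle\cdot,\cdot\rangle$ bilinearly.

\section{Functional setting and main results}\label{sec:statements}

When $\Psi$ does not vanish we write $\Psi=\sqrt{1-\eta}\,e^{i\theta}$ and $\xi=-\theta'$. The energy is finite when $Z=(\eta,\xi,\Phi)$ belongs to
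\[X=H^1(\R)\times L^2(\R)\times H^1(\R;\C).\]
The energy, the total momentum and the mass are
\begin{gather*}
E(Z)=\int_\R\frac{(\eta')^2}{8(1-\eta)}+\frac{1-\eta}{2}\xi^2+\frac{\eta^2}{4}+\frac{|\Phi'|^2}{2}-\frac\alpha2\eta|\Phi|^2+\frac\beta4|\Phi|^4,\\
P(Z)=\frac12\int_\R\eta\xi+\Im(\bar\Phi\Phi'),\qquad M(Z)=\frac12\int_\R|\Phi|^2.
\end{gather*}
They are conserved by \eqref{GPS}, which takes the form
\[\partial_tZ=JE'(Z),\qquad J(f_1,f_2,g)=(-2f_2',-2f_1',-ig).\]
By \cite[Section~2]{KMeMi}, the Cauchy problem for \eqref{GPS} is globally well posed for finite--energy data. Moreover, every solution is a limit in the energy topology, locally uniformly in time, of solutions with $\Psi'\in H^2$ and $\Phi\in H^3$. We call the latter \emph{regular}.

A \emph{soliton} with parameters $0<|c|<\sqrt2$ and $\mu>0$ is an even critical point $S=(\eta,\xi,v)\in X$ of the action
\[\cA(Z)=E(Z)-\frac c2\int_\R\eta\xi+\mu M(Z),\]
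with $\eta<1$ and $v\not\equiv0$ real. Equivalently, $\xi=c\eta/(2(1-\eta))$ and
\begin{equation}\label{profile}
\begin{cases}
\displaystyle-\frac{\eta''}{4(1-\eta)}-\frac{(\eta')^2+c^2\eta(2-\eta)}{8(1-\eta)^2}+\frac\eta2=\frac\alpha2v^2,\\[2mm]
-v''+(\mu-\alpha\eta+\beta v^2)v=0.
\end{cases}
\end{equation}
The multiplier $\lambda$ of \cite{LM} is $\alpha-\mu$. We set
\[\cG_{y,\vartheta,c}(\eta,\xi,\Phi)=(\eta,\xi,e^{i\vartheta+icx/2}\Phi)(\cdot-y),\qquad \cG_c=\cG_{0,0,c}.\]
The solution \eqref{ansatz} is then $\cG_{ct,(\mu+c^2/4)t,c}S$.

\begin{definition}\label{def:stab}
A soliton $S$ is \emph{orbitally stable} if there are $\delta_0,C>0$ such that, whenever $\delta=\|Z(0)-\cG_cS\|_X\leq\delta_0$, the component $\Psi$ never vanishes and
\[\sup_{t\in\R}\ \inf_{y,\vartheta}\|Z(t)-\cG_{y,\vartheta,c}S\|_X\leq C\delta.\]
It is \emph{asymptotically stable} if, in addition, for each such solution there are a soliton $S_+$ with parameters $(c_+,\mu_+)$ and functions $y(t),\vartheta(t)$ such that
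\[\|S_+-S\|_X+|c_+-c|+|\mu_+-\mu|\leq C\delta\]
and, as $t\to+\infty$,
\[\cG_{y(t),\vartheta(t),c_+}^{-1}Z(t)\rightharpoonup S_+\ \text{ in }X,\qquad y(t)/t\to c_+.\]
\end{definition}

In particular, $(\Psi,\Phi)(\cdot+y(t),t)$ converges locally uniformly to a dark--bright profile, up to a phase in each component. No symmetry or additional decay is required of the data.

For $\alpha=\beta=1$, the solitons are
\begin{equation}\label{manakov}
\eta=\frac{\mu}{r^2}\sech^2(\sqrt\mu x),\qquad v=\sqrt{\mu(r^{-2}-2)}\,\sech(\sqrt\mu x),\qquad r^2=\mu+\frac{c^2}4,
\end{equation}
where $(c,\mu)$ ranges over $\mathcal M=\{c\neq0,\ \mu>0,\ r^2<1/2\}$. Their mass $\|v\|_2^2$ takes every positive value. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mathcal K\subset\mathcal M$ be compact. There is $\rho>0$ such that, for $(c,\mu)\in\mathcal K$ and $|\alpha-1|+|\beta-1|<\rho$, there is a unique soliton with parameters $(c,\mu)$ near \eqref{manakov}. It is orbitally stable. It is asymptotically stable if and only if $(\alpha,\beta)\neq(1,1)$.
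\end{theorem}

For general couplings, we shall see in Lemma~\ref{lem:small} that a branch of solitons $S_{c,m}$, with $\|v\|_2^2=m$ small, bifurcates from each dark soliton.

\begin{theorem}\label{thm:small}
Let $\alpha>0$ and $\beta\geq0$, with $(\alpha,\beta)\neq(1,1)$. There is a finite set $\mathcal Z_\alpha$, empty if $\alpha<3$, with the following property. For every compact set $\mathcal K\subset\{0<|c|<\sqrt2\}\setminus\mathcal Z_\alpha$ there is $m_0>0$ such that $S_{c,m}$ is asymptotically stable for all $c\in\mathcal K$ and $0<m<m_0$.
\end{theorem}

Both theorems rest on a criterion that is valid for all couplings and masses. Let $H=\cA''(S)$ and
\[e_1=S',\qquad e_2=(0,0,iv),\qquad e_3=(\xi/2,\eta/2,-iv'),\qquad e_4=(0,0,v).\]
Then $He_1=He_2=0$, $Je_3=-e_1$ and $Je_4=-e_2$, and $e_1,e_2$ are orthogonal to $e_3,e_4$. The usual energetic stability condition \cite{GSS} reads
\begin{equation}\label{C}\tag{C}
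\langle Hf,f\rangle\geq c_0\|f\|_X^2\quad\text{for some $c_0>0$ and all $f\in X$ orthogonal to }e_1,\dots,e_4.
\end{equation}
Let $Y$ be the space of those $f$ with $f_1\in H^1$, $f_2\in L^2$, $g\in H^1_\loc$ and $g'\in L^2$. A \emph{mode} of frequency $\omega\in\R\setminus\{0\}$ is a nonzero solution, in the complexification of $Y$, of
\[JHf=-i\omega f.\]
Modes include the eigenfunctions, and also those threshold resonances that carry no sound wave.

\begin{theorem}\label{thm:criterion}
A soliton that satisfies \eqref{C} is orbitally stable. If moreover it has no mode, then it is asymptotically stable.
\end{theorem}

\begin{remark}
The proof also shows that the local energy of the radiation is integrable in time; see \eqref{integrable}. We do not treat the speed $c=0$, where $u$ vanishes. When the mass is large and the couplings are far from $(1,1)$, we obtain only the conditional Theorem~\ref{thm:criterion}.
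\end{remark}

\section{Basics of modulation theory}\label{sec:basics}

The origin is a hyperbolic equilibrium of \eqref{profile}, so solitons decay exponentially. We fix $\gamma>0$ with $4\gamma<\min\{\sqrt\mu,\sqrt{2-c^2}\}$. A function is called \emph{localized} if it and all its derivatives are $O(e^{-2\gamma|x|})$. Smoothness and convergence of families of solitons refer to the parameters $(\alpha,\beta,c,\mu)$ and to the spaces $\sech(3\gamma x)H^k(\R)$, for all $k$.

Let $L$ be the linearization of \eqref{profile}. In these spaces it is a compact perturbation of an invertible operator, hence Fredholm of index zero. Put $n=1-\eta$ and $\ell=-\partial_x^2+\mu-\alpha\eta+\beta v^2$. The equation $Hf=0$ is equivalent to
\[L(f_1,\Re g)=0,\qquad f_2=\frac{cf_1}{2n^2},\qquad \ell\,\Im g=0.\]
Since $\cA'(S)=0$, a direct expansion gives $\cR(f):=\cA(S+f)-\cA(S)=\int_\R\fr$, where
\begin{equation}\label{density}
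\begin{aligned}
\fr={}&\frac{(f_1'-n'f_1/n)^2}{8(n-f_1)}+\frac{n-f_1}{2}f_2^2-\frac{c}{2n}f_1f_2+\frac{f_1^2}4\\
&+\frac{|g'|^2}{2}+\frac{\mu-\alpha\eta+\beta v^2}{2}|g|^2-\frac\alpha2f_1\varrho+\frac\beta4\varrho^2,\qquad\varrho=2v\Re g+|g|^2.
\end{aligned}
\end{equation}
The quadratic part of $\cR$ is $\frac12\langle Hf,f\rangle$. Because $c^2<2$, it is a compact perturbation of a coercive form on $X$.

We allow a sequence of solitons to converge to a \emph{degenerate soliton}, meaning that $v\to0$ while $\tilde v=v/\|v\|_2$ converges. In that case we replace $v$ by $\tilde v$ in $e_2$ and $e_4$. Condition \eqref{C} is open for this convergence.

\begin{lemma}\label{lem:small}
Let $0<|c|<\sqrt2$, $\kappa=\sqrt{2-c^2}/2$, and let $\nu>0$ solve $\nu(\nu+1)=2\alpha$. For small $m\geq0$, system \eqref{profile} has a unique even solution with $v=\sqrt m\,\tilde v$, $\|\tilde v\|_2=1$, and $(\eta,\tilde v,\mu)$ close to
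\[\eta_0=2\kappa^2\sech^2(\kappa x),\qquad\tilde v_0=\mathrm{const}\cdot\sech^\nu(\kappa x)>0,\qquad\mu_0=\kappa^2\nu^2.\]
The triple $(\eta,\tilde v,\mu)$ is a smooth function of $(c,m,\tilde\beta)$, where $\tilde\beta=\beta m$, and $\eta=\eta_0$ when $m=0$. The resulting soliton $S_{c,m}$ satisfies \eqref{C}.
\end{lemma}

\begin{proof}
Divide the second equation by $\sqrt m$, and regard $m$ and $\tilde\beta$ as independent parameters. At $m=\tilde\beta=0$ the linearization in $(\eta,\tilde v,\mu)$ is triangular. Its first block is invertible on even functions, since its kernel is spanned by $\eta_0'$. Its second block, together with the normalization, is invertible because $\tilde v_0$ is the simple ground state of $\ell$. The implicit function theorem applies.

At $m=\tilde\beta=0$, the operator $H$ is the direct sum of $\ell$ and the Hessian at the scalar dark soliton. The latter is coercive on $H^1\times L^2$ under orthogonality to $(\eta',\xi')$ and $(\xi,\eta)$, by \cite[Proposition~1]{BGS14}. The former is coercive on $\tilde v_0^\perp$. So \eqref{C} holds at $m=0$, and hence for small $m$.
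\end{proof}

Let $(\dot S,\dot c,\dot\mu)$ be an even solution of the linearized soliton equation, and put $\dot S^\sharp=\dot S+(0,0,\frac i2\dot c\,xv)$. This is $\cG_c^{-1}$ applied to the variation of $\cG_cS$. It is orthogonal to $e_1$ and $e_2$ by parity, and
\begin{equation}\label{tangent}
H\dot S^\sharp=\dot c\,e_3-\dot\mu\,e_4,\qquad \dot P=\langle\dot S^\sharp,e_3+\tfrac c2e_4\rangle,\qquad\dot M=\langle\dot S^\sharp,e_4\rangle,
\end{equation}
where $P$ and $M$ are evaluated at $\cG_cS$.

Assume \eqref{C}. If $\dot P=\dot M=0$, then \eqref{tangent} gives $\dot S^\sharp=0$, and so $\dot c=\dot\mu=0$. By the Fredholm alternative and the implicit function theorem, $S$ therefore belongs to a smooth family of solitons $S_\sigma$ parametrized by $\sigma=(P,M)$. We write $S=S_{\sigma_0}$.

We shall use the two Hilbert norms
\begin{align*}
\|f\|_\loc^2&=\int_\R e^{-\gamma|x|}\big(f_1^2+(f_1')^2+f_2^2+|g|^2+|g'|^2\big),\\
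[f]^2&=\int_\R e^{-\gamma|x|}\Big(f_1^2+\Big|\int_0^xf_2\Big|^2+|g|^2\Big).
\end{align*}
Hardy's inequality gives $[f]\lesssim\|f\|_\loc$. If $e$ is localized and $\|f\|_X$ is small, then
\begin{equation}\label{pairings}
|\langle f,e\rangle|\lesssim[f],\qquad|\langle\cR'(f)-Hf,e\rangle|\lesssim\|f\|_\loc^2.
\end{equation}

\begin{lemma}\label{lem:mod}
Assume \eqref{C}, and let $\delta=\|Z(0)-\cG_cS\|_X$ be small. Then, for all $t$,
\[Z(t)=\cG_{y(t),\vartheta(t),c(\sigma(t))}\big(S_{\sigma(t)}+f(t)\big),\qquad\|f(t)\|_X+|\sigma(t)-\sigma_0|\lesssim\delta,\]
with $f$ orthogonal to $e_1(\sigma),\dots,e_4(\sigma)$. For regular solutions,
\begin{equation}\label{feq}
\partial_tf=J\cR_\sigma'(f)+b_1(e_1+f')+b_2\big(e_2+(0,0,ig)\big)-\dot\sigma\cdot\partial_\sigma S^\sharp-\tfrac i2\dot c\,(0,0,xg),
\end{equation}
where $b_1=\dot y-c$ and $b_2=\mu+c^2/4+cb_1/2-\dot\vartheta$. Moreover,
\begin{equation}\label{modest}
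|b|\lesssim[f]+\|f\|_\loc^2,\qquad|\dot\sigma|\lesssim\|f\|_\loc^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{tangent}, the Jacobian of the four orthogonality conditions with respect to $(y,\vartheta,\sigma)$ is invertible. Thus the decomposition exists as long as $Z(t)$ stays near the orbit of $\cG_cS$.

Orthogonality to $e_3$ and $e_4$ gives $(P,M)(Z)=\sigma+O(\|f\|_X^2)$. Let $d(\sigma)=E(\cG_cS_\sigma)$. Since $\cA=(E-cP+(\mu+c^2/4)M)\circ\cG_c$, we have $\nabla d=(c,-\mu-c^2/4)$, and therefore
\[E(Z)-d\big(P(Z),M(Z)\big)=\cR_\sigma(f)+O(\|f\|_X^4).\]
The left side is conserved, and the right side is comparable to $\|f\|_X^2$ by \eqref{C}. A continuity argument gives the bounds for all times.

Equation \eqref{feq} follows by substitution. Differentiating the orthogonality to $e_1,e_2$ and using \eqref{pairings}, we get
\[|b|\lesssim[f]+\|f\|_\loc^2+(|b|+|\dot\sigma|)[f].\]
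For $j=3,4$ the linear term $\langle JHf,e_j\rangle=\langle f,He_{j-2}\rangle$ vanishes, so that
\[|\dot\sigma|\lesssim\|f\|_\loc^2+(|b|+|\dot\sigma|)[f].\]
These two inequalities imply \eqref{modest}.
\end{proof}

Lemma~\ref{lem:mod} proves the first assertion of Theorem~\ref{thm:criterion}.

\section{Properties of the virial functional}\label{sec:virial}

Let $\epsilon_0>0$ be a small constant, to be fixed in Lemma~\ref{lem:virial}. Take $R_0\geq1$ such that $|x|e^{-\gamma|x|}\leq\epsilon_0$ for $|x|\geq R_0$. Let $\zeta_0>0$ be smooth, even and nondecreasing in $|x|$, with $\zeta_0^2$ proportional to $\cosh(x/\epsilon_0)$ on $[-R_0,R_0]$ and $\zeta_0=1$ for $|x|\geq R_0+1$. Let $d_0$ be smooth, even and convex, with $d_0=|x|$ for $|x|\geq1$. For $A\geq4/\gamma$ we define
\[\zeta=\zeta_0\,e^{-d_0/A},\qquad\varphi(x)=\int_0^x\zeta^2.\]
The factor $\zeta_0$, in the spirit of \cite{Doi}, absorbs the variable coefficients of highest order. Indeed, $e^{-\gamma|x|}\int_0^{|x|}\zeta_0^2\leq\epsilon_0\zeta_0^2$, and so
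\begin{equation}\label{weight}
e^{-2\gamma|x|}|\varphi|\leq\epsilon_0\zeta^2,\qquad|\varphi|\leq\min\{|x|,A\}.
\end{equation}
Set
\[\|f\|_A^2=\int_\R\zeta^2\big(f_1^2+(f_1')^2+f_2^2\big)+\int_\R|(\zeta g)'|^2+\int_{-1}^1|g|^2.\]
Since $|\zeta g|\lesssim(1+|x|)^{1/2}\|f\|_A$, we have $\|f\|_\loc\lesssim\|f\|_A$ uniformly in $A$. Below, $C_A$ denotes constants that depend on $A$. All other constants are independent of $A$, and are uniform along convergent sequences of solitons.

The virial functional is
\[I(f)=\frac12\int_\R\varphi\,\big(f_1f_2+\Im(\bar gg')\big).\]
Its derivative along $J\cR'(f)$ equals
\[\mathcal V(f)=\Big\langle\cR'(f),\big((\varphi f_1)',(\varphi f_2)',\varphi g'+\tfrac12\varphi'g\big)\Big\rangle.\]
An integration by parts gives
\begin{equation}\label{virialid}
\mathcal V(f)=\int_\R\varphi'\,\mathfrak T-\varphi\,\partial_x\fr+\varphi''\Big(f_1\fr_{f_1'}+\frac12\Re(\bar gg')\Big).
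\end{equation}
Here $\partial_x\fr$ is the derivative with respect to the explicit dependence on $x$ in \eqref{density}, and
\[\mathfrak T=f_1\fr_{f_1}+2f_1'\fr_{f_1'}+f_2\fr_{f_2}+\tfrac12g\cdot\fr_g+\tfrac32g'\cdot\fr_{g'}-\fr.\]
We take \eqref{virialid} as the definition of $\mathcal V$, and denote its quadratic part by $\mathcal V_2$.

\begin{lemma}\label{lem:virial}
There are $\epsilon_0,A_0,c_1,C_1>0$ such that, for $A\geq A_0$ and $\|f\|_X$ small in terms of $A$,
\[\mathcal V(f)\geq c_1\|f\|_A^2-C_1[f]^2.\]
The same inequality holds for $\mathcal V_2$ and all $f\in Y$.
\end{lemma}

\begin{proof}
Let $\mathfrak e=e^{-2\gamma|x|}(|f_1|+|g|)(|f_1|+|f_1'|+|f_2|+|g|)$. From \eqref{density},
\begin{align*}
\mathfrak T={}&\frac{3(f_1')^2}{8n}+n\Big(\frac{f_2^2}2-\frac c2f_1f_2+\frac{f_1^2}4\Big)+|g'|^2\\
&+O\big(\mathfrak e+|f_1|((f_1')^2+f_2^2+|g|^2)+|g|^4\big),\\
|\partial_x\fr|\leq{}&C_*e^{-2\gamma|x|}\big((f_1')^2+f_2^2\big)+C\mathfrak e.
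\end{align*}
Note that the term $\mu|g|^2$ has cancelled. Since $c^2<2$, the first two terms of $\mathfrak T$ are at least $c_*(f_1^2+(f_1')^2+f_2^2)$ for some $c_*>0$. We fix $\epsilon_0=c_*/(4C_*)$. By \eqref{weight}, the term containing $C_*$ is then absorbed. The terms containing $\mathfrak e$ contribute $O([f]\,\|f\|_\loc)$.

Next, $|\varphi''|\leq2\zeta^2/A$ outside a fixed interval. Thus the integral of $\varphi''f_1\fr_{f_1'}$ is $O(A^{-1}\|f\|_A^2+[f]\,\|f\|_\loc)$. For the bright component, set $G=\zeta g$. Then
\[\int_\R\varphi'|g'|^2+\frac12\varphi''\Re(\bar gg')=\int_\R|G'|^2+\frac12(\log\zeta)''|G|^2.\]
The function $(\log\zeta)''$ is bounded and compactly supported, uniformly in $A$, so the last term is $O([f]^2)$. Young's inequality now proves the claim for $\mathcal V_2$ when $A$ is large.

For the terms of higher order it suffices to prove, as in \cite{KMM}, that
\[\int_\R\zeta^2|g|^4\leq C_A\|g\|_\infty^2\|f\|_A^2.\]
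This is clear on $|x|\leq R:=R_0+1$. On $x>R$, an integration by parts gives
\[\int_R^\infty e^{2x/A}|G|^4\leq2A\int_R^\infty e^{2x/A}|G|^3|G'|\leq2A\|g\|_\infty\Big(\int_R^\infty e^{2x/A}|G|^4\Big)^{1/2}\|G'\|_2,\]
and the same argument applies on $x<-R$. Hence the terms of higher order contribute at most $C_A\|f\|_X\|f\|_A^2$.
\end{proof}

\begin{proposition}\label{prop:virial}
In the setting of Lemma~\ref{lem:mod}, let the solution be regular, let $A\geq A_0$, and let $\delta$ be small in terms of $A$. Then, for all $t_*>0$,
\[\int_0^{t_*}\|f\|_A^2\,dt\leq C_A\delta^2+C_2\int_0^{t_*}[f]^2\,dt.\]
\end{proposition}

\begin{proof}
We differentiate $I(f)$ using \eqref{feq}. The first term gives $\mathcal V(f)$. The terms containing $e_1$, $e_2$ and $\partial_\sigma S^\sharp$ give $O((|b|+|\dot\sigma|)[f])$. The term $b_2(0,0,ig)$ gives zero. The term $b_1f'$ gives
\[-\frac{b_1}2\int_\R\zeta^2f_1f_2+\Im(\bar GG')=O(|b|\,\delta\,\|f\|_A).\]
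The last term gives $-\frac{\dot c}4\int\varphi|g|^2=O(A\delta^2|\dot\sigma|)$. By \eqref{modest} and Lemma~\ref{lem:virial},
\[\frac{d}{dt}I(f)\geq(c_1-C_A\delta)\|f\|_A^2-C[f]^2.\]
We integrate in time and use $|I(f)|\lesssim A\delta^2$.
\end{proof}

We also need a linear version of this estimate. For $\omega\in\R$, consider the problem
\begin{equation}\label{P}
JHf+i\omega f+b_1e_1+b_2e_2=0,\qquad f\in Y,\quad b\in\C^2,\quad\langle f,e_j\rangle=0\ \ (1\leq j\leq4).
\end{equation}
For $\omega\neq0$, its nonzero solutions correspond to modes. Indeed, if $f\neq0$ solves \eqref{P}, then $f+(b_1e_1+b_2e_2)/(i\omega)$ is a mode. Conversely, a mode is orthogonal to $e_3$ and $e_4$, and removing its projection on the span of $e_1,e_2$ gives a nonzero solution of \eqref{P}.

\begin{lemma}\label{lem:linvirial}
If $\omega\neq0$, every solution of \eqref{P} satisfies $|b|+\|f\|_A\leq C[f]$ for all $A\geq A_0$, with $C$ independent of $\omega$.
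\end{lemma}

\begin{proof}
Pairing the equation with $e_1$ and $e_2$ gives $|b|\lesssim[f]$. As a solution of an ordinary differential system, $f$ is smooth. Replace $\varphi$ by $\varphi_R=\varphi\,\chi(x/R)$, where $\chi$ is a smooth cutoff equal to one near the origin. The derivative of $I$ along the periodic function $\Re(e^{-i\omega t}f)$ has mean zero. Hence, with the weight $\varphi_R$,
\[\mathcal V_2(\Re f)+\mathcal V_2(\Im f)=O(|b|[f]).\]
In the quadratic part of \eqref{virialid}, the only term that contains an undifferentiated $g$ without a localized coefficient is $\varphi_R''\Re(\bar gg')$. Since $|g|\lesssim1+|x|^{1/2}$ and $g'\in L^2$, we may let $R\to\infty$. Lemma~\ref{lem:virial} concludes the proof.
\end{proof}

\section{Compactness of approximate modes}\label{sec:compactness}

We write $b\cdot e=b_1e_1+b_2e_2$.

\begin{lemma}\label{lem:compact}
Let $S_n\to S$, where $S$ is a possibly degenerate soliton satisfying \eqref{C}. Let $A_n\to\infty$ and $\omega_n\in\R$. Suppose that
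\[[f_n]=1,\qquad\|f_n\|_{A_n}+|b_n|\leq C,\qquad\langle f_n,e_j(S_n)\rangle\to0\ \ (1\leq j\leq4),\]
and that $JH_nf_n+i\omega_nf_n+b_n\cdot e(S_n)\to0$ in the sense of distributions. Then, up to a subsequence, $\omega_n\to\omega\in\R\setminus\{0\}$, $b_n\to b$ and $[f_n-f]\to0$, where $(f,b)$ is a nonzero solution of \eqref{P}. In particular, $S$ has a mode.
\end{lemma}

\begin{proof}
The functions $f_{n,1}$, $\int_0^xf_{n,2}$ and $g_n$ are bounded in $H^1_\loc$. They are also uniformly $O((1+|x|)^{1/2}e^{\gamma|x|/4})$. So a subsequence converges in the norm $[\,\cdot\,]$ to some $f$ with $[f]=1$. Since $\zeta\to\zeta_0$ in $C^1_\loc$, weak lower semicontinuity gives $f\in Y$.

If $|\omega_n|\to\infty$, dividing the equation by $\omega_n$ shows that $f=0$, which is false. We may thus assume that $\omega_n\to\omega$ and $b_n\to b$, and then \eqref{P} holds.

Suppose that $\omega=0$. Then $J(Hf-b_1e_3-b_2e_4)=0$. The first two components of the bracket are constants that belong to $H^{-1}$, so they vanish. The third component vanishes too, which gives $-g''+\mu g\in L^2$ and so $g\in H^2$. Therefore $f$ lies in the complexification of $X$ and $Hf=b_1e_3+b_2e_4$. Condition \eqref{C} gives $f=0$, a contradiction.
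\end{proof}

\begin{corollary}\label{cor:modes}
Let $S_n\to S$ be as in Lemma~\ref{lem:compact}, and suppose that each $S_n$ has a mode. After normalization and extraction, these modes converge in the norm $[\,\cdot\,]$ to a mode of $S$, and their frequencies converge to its frequency.
\end{corollary}

\begin{proof}
Apply Lemmas~\ref{lem:linvirial} and~\ref{lem:compact} to the associated solutions of \eqref{P}.
\end{proof}

\begin{corollary}\label{cor:freq}
Suppose that $S$ satisfies \eqref{C} and has no mode. For every $\epsilon>0$ there is $A\geq A_0$ such that, for all $\omega\in\R$, $b\in\C^2$ and $f$ in the complexification of $X$,
\[[f]^2\leq\epsilon\big(\|f\|_A^2+|b|^2\big)+A\Big(\|JHf+i\omega f+b\cdot e\|_{H^{-2}(-A,A)}^2+\sum_{j=1}^4|\langle f,e_j\rangle|^2\Big).\]
\end{corollary}

\begin{proof}
Otherwise, counterexamples for $A=n$, normalized by $[f_n]=1$, would satisfy the hypotheses of Lemma~\ref{lem:compact} with $S_n=S$.
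\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
It remains to prove asymptotic stability. Fix $\epsilon>0$, take $A$ from Corollary~\ref{cor:freq}, and let $\delta$ be small in terms of $A$. Assume first that the solution is regular. With $H$ and $e_j$ frozen at $S$, Lemma~\ref{lem:mod} gives $\partial_tf=JHf+b\cdot e+\mathcal N$, where
\[|b|\leq C\|f\|_A,\qquad\|\mathcal N\|_{H^{-2}(-A,A)}+\sum_j|\langle f,e_j\rangle|\leq C_A\delta\|f\|_A.\]
For the nonlinear terms we have used \eqref{density} and the embedding $L^1\subset H^{-1}$.

Let $t_*>2$, and let $\chi(t)$ be a cutoff supported in $[0,t_*]$ and equal to one on $[1,t_*-1]$. Then
\[\partial_t(\chi f)=JH(\chi f)+\chi b\cdot e+\chi\mathcal N+\dot\chi f.\]
We apply Corollary~\ref{cor:freq} to the Fourier transform in time of $(\chi f,\chi b)$ and integrate in $\omega$. All the norms involved are Hilbert norms, so Plancherel's theorem yields
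\[\int_0^{t_*}[f]^2\,dt\leq(C_3\epsilon+C_A\delta^2)\int_0^{t_*}\|f\|_A^2\,dt+C_A\delta^2.\]
The constant $C_3$ is independent of $A$, as is the constant $C_2$ in Proposition~\ref{prop:virial}. We choose $\epsilon=1/(4C_2C_3)$, which fixes $A$, and then take $\delta$ small. Combining the two estimates, we obtain
\begin{equation}\label{integrable}
\int_0^\infty\|f(t)\|_\loc^2\,dt\leq C\delta^2.
\end{equation}
By approximation, \eqref{integrable} and the time--integrated forms of \eqref{feq} and \eqref{modest} hold for all finite--energy solutions.

It follows from \eqref{modest} that $\sigma(t)$ converges to some $\sigma_+$, and that $y(t)=\int_0^tc+O(1+\sqrt t)$. For every test function $e$, the function $t\mapsto\langle f(t),e\rangle$ is Lipschitz by \eqref{feq} and square integrable by \eqref{integrable}. Hence it tends to zero. Since $f$ is bounded in $X$, we get $f(t)\rightharpoonup0$. The theorem follows with $S_+=S_{\sigma_+}$.
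\end{proof}

The next identity expresses the fact that a mode emits no sound.

\begin{lemma}\label{lem:green}
Let $H$ and $H^0$ be the Hessians at two possibly degenerate solitons with the same speed. Let $f$ be a mode of $H$ with frequency $\omega$. Let $F$ solve $JH^0F=i\omega F$, and assume that all its derivatives are bounded and that its third component is localized. Then
\[\langle f,(H-H^0)F\rangle=0.\]
\end{lemma}

\begin{proof}
Test the equation $JHf=-i\omega f$ against $\chi(x/R)H^0F$, and move all derivatives away from $f$. This gives $i\omega\langle f,\chi(x/R)(H-H^0)F\rangle=r_R$, where $r_R$ collects the derivatives of the cutoff. We have
\[|r_R|\lesssim R^{-1}\int_{|x|\simeq R}(|f_1|+|f_2|)+e^{-\gamma R},\]
which tends to zero as $R\to\infty$. Finally, $(H-H^0)F$ is localized.
\end{proof}

\section{Properties of the Manakov solitons}\label{sec:manakov}

In this section $\alpha=\beta=1$, $\kappa=\sqrt\mu$, $s=\sech x$ and $T=\tanh x$. We pass to the rest frame of the soliton by a Galilean transformation, and rescale $(t,x,\Psi,\Phi)$ to $(\kappa^2t,\kappa x,\Psi/\kappa,\Phi/\kappa)$. The system becomes
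\[\cS\phi_1=\cS\phi_2=0,\qquad\cS=i\partial_t+\partial_x^2-V,\qquad V=|\phi_1|^2+|\phi_2|^2-n_0,\qquad n_0=\kappa^{-2}.\]
With $\psi_q=e^{iqx-iq^2t}(T-iq)$, the soliton \eqref{manakov} becomes
\[\phi_1=D\psi_p,\qquad\phi_2=Bse^{it},\qquad V=-2s^2,\]
where
\[p=-\frac c{2\kappa}\neq0,\qquad D^2=\frac{n_0}{1+p^2}=B^2+2.\]
The value $B=0$ gives the scalar dark soliton.

In the linearized system we treat $\delta\phi_j$ and $\delta\bar\phi_j$ as independent unknowns. A solution for which $\delta\phi_j/\phi_j$ and $\delta\bar\phi_j/\bar\phi_j$ are proportional to $e^{-i\omega t}$ gives, in the original variables, a solution of $JHf=-i\kappa^2\omega f$. This is an ordinary differential system of order eight.

We first recall the binary Darboux calculus \cite{MS} in the form that we need. If $\cS\psi=\cS\bar\chi=0$, there is a potential $\Omega(\chi,\psi)$, unique up to a constant, with
\[\partial_x\Omega=\chi\psi,\qquad i\partial_t\Omega=\chi'\psi-\chi\psi'.\]
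For any function $U$,
\begin{equation}\label{product}
\cS\big(U\,\Omega(\chi,\psi)\big)=(\cS U)\,\Omega(\chi,\psi)+2(U\chi)'\psi.
\end{equation}
A \emph{triple} with parameter $z$ consists of a solution of $\cS\psi=0$ and potentials $w_j=\Omega(\bar\phi_j,\psi)$, $j=1,2$, such that
\[2\psi'=\phi_1w_1+\phi_2w_2+z\psi.\]
A \emph{dual triple} $(\chi,\tilde w_1,\tilde w_2)$ with parameter $\tilde z$ is the complex conjugate of a triple with parameter $\bar{\tilde z}$. Differentiation in $x$ and in $t$ shows that
\begin{equation}\label{bilinear}
w_1\tilde w_1+w_2\tilde w_2-2\psi\chi=-(z+\tilde z)\,\Omega(\chi,\psi)+\text{const}.
\end{equation}
Suppose that $z+\tilde z=0$. By \eqref{product} and \eqref{bilinear}, the following is a solution of the linearized system:
\begin{equation}\label{first}
\delta\phi_j=\psi\tilde w_j,\qquad\delta\bar\phi_j=\chi w_j,\qquad\delta|\phi_j|^2=(w_j\tilde w_j)',\qquad\delta V=2(\psi\chi)'.
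\end{equation}

At the soliton, one checks directly that for $q\in\C\setminus\{p\}$ there is a triple $\mathrm I_q$ given by
\[\psi=\psi_q,\qquad w_1=-De^{i(q-p)x-i(q^2-p^2)t}\Big(T+i\frac{1+pq}{q-p}\Big),\qquad w_2=-Be^{iqx-i(1+q^2)t}s,\]
with parameter $z(q)=i(2q+n_0/(q-p))$. The conjugate of $\mathrm I_{\bar q}$ is a dual triple $\mathrm I_q^*$ with parameter $-z(q)$. For $K\in\C$ there is also a dual triple $\mathrm{II}_K$ given by
\[\chi=se^{-it},\qquad\tilde w_1=-De^{ipx-i(1+p^2)t}s,\qquad\tilde w_2=B(T+K),\qquad\tilde z=iD^2p-B^2K.\]
Formula \eqref{first} then yields two families of solutions.

\emph{Sound waves} come from $\mathrm I_{p_1}$ and $\mathrm I^*_{p_2}$ with $(p_1-p)(p_2-p)=n_0/2$. Put $k=p_1-p_2$ and $\omega=p_1^2-p_2^2$. For $\omega\neq0$ we have $p_{1,2}=(\omega/k\pm k)/2$, and the condition becomes
\begin{equation}\label{quartic}
k^4+2(D^2+B^2p^2)k^2+4p\omega k-\omega^2=0.
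\end{equation}
This quartic is strictly convex on $\R$ and negative at $0$. It has two simple real roots $k_-<0<k_+$ and two nonreal roots. Since $p\omega\neq0$, we have $k_+^2\neq k_-^2$. Omitting the factor $e^{-i\omega t}$,
\begin{equation}\label{sound}
\delta V=2\big(e^{ikx}(T-ip_1)(T+ip_2)\big)',\qquad\delta\phi_2,\ \delta\bar\phi_2=O(Bs|e^{ikx}|).
\end{equation}

\emph{Bright waves} exist for $B>0$. They come from $\mathrm I_q$ and $\mathrm{II}_K$ with $B^2K=iD^2p+z(q)$, and their frequency is $\omega=1+q^2$. Here $\delta\phi_2=B\psi_q(T+K)$, and the other three components are $O(s|e^{iqx}|)$. At $q=p$ we first multiply by $q-p$ and then pass to the limit.

\begin{lemma}\label{lem:manmodes}
For $B>0$, the only modes are the multiples of the bright wave with $q=0$ and their conjugates. For $B=0$, the linearization at the scalar dark soliton has no mode.
\end{lemma}

\begin{proof}
Fix $\omega\in\R\setminus\{0\}$ and let $B>0$. We have four sound waves, two bright waves with $q^2=\omega-1$, and the conjugates of two bright waves with $q^2=-\omega-1$. When $q=0$, we take the $q$--derivative as the second bright wave. It grows linearly.

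We claim that the leading coefficient of each of these solutions is nonzero at both $+\infty$ and $-\infty$. For a sound wave, \eqref{sound} shows that we need $p_1,p_2\neq\pm i$. If one of them equals $\pm i$, then the other equals $-(B^2p\pm iD^2)/2$. Its square must be real. This forces $B=0$, and then $\omega=0$, which is excluded.

For a bright wave we need $q\neq\pm i$, which holds since $\omega\neq0$, and $K\neq\pm1$. If $q$ is real, then $K$ is imaginary. If $q=i\tau$ with $\tau$ real, then
\[\Im(B^2K)=D^2p\,\frac{\tau^2-1}{p^2+\tau^2}\neq0.\]
This proves the claim.

The leading terms of the three groups lie in different components: in the dark components, in $\delta\phi_2$, and in $\delta\bar\phi_2$. Within each group they have different exponents, or differ by a factor $x$. So they cannot cancel. By considering the fastest growing terms at each end, we see that the eight solutions form a basis, and that a combination in $Y$ can only involve real $k$ and $q$. The conditions $f_1\in L^2$ and $g'\in L^2$ then leave only the bounded wave with $q=0$, which does belong to $Y$.

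For $B=0$, the same argument applies to the four sound waves.
\end{proof}

\begin{lemma}\label{lem:mancoer}
For every $(c,\mu)\in\mathcal M$, the operator $L$ is invertible on even functions, and \eqref{C} holds.
\end{lemma}

\begin{proof}
The solutions of $L(f_1,g)=0$ that decay at $+\infty$ form a plane, which contains $(\eta',v')$. Consider the sound wave with $\omega=0$ and $p_1=-p_2=i\varkappa/2$, where $\varkappa^2=2(D^2+B^2p^2)>4$. It decays at $+\infty$, so it solves $Hf=0$ and gives a second element of this plane. By \eqref{sound}, it grows at $-\infty$. Hence $\ker L$ is spanned by the odd function $(\eta',v')$, and $\ker H$ is spanned by $e_1$ and $e_2$.

By reflection we may assume $c>0$. Write $\kappa=r\sin\theta$ and $c=2r\cos\theta$. From \eqref{manakov},
\[P=\theta-r^2\sin2\theta,\qquad M=(r^{-1}-2r)\sin\theta,\]
and therefore
\[\det\frac{\partial(P,M)}{\partial(r,\theta)}=\sin\theta\,\big((r^{-1}-2r)^2+8\sin^2\theta\big)>0.\]

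The subset of the connected set $\mathcal M\cap\{c>0\}$ where \eqref{C} holds is open. It is nonempty by Lemma~\ref{lem:small}. At a point of its closure, the form $\langle Hf,f\rangle$ is nonnegative on $\{e_1,\dots,e_4\}^\perp$. If it is not coercive there, it has a null vector $f\neq0$, and $Hf$ is a combination of the $e_j$. Pairing with $e_1$ and $e_2$ shows that only $e_3$ and $e_4$ occur. By \eqref{tangent}, we get $f\in\dot S^\sharp+\ker H$ for some tangent vector to the family \eqref{manakov}. Orthogonality to $e_3,e_4$ gives $\dot P=\dot M=0$, so this tangent vector is zero. Orthogonality to $e_1,e_2$ then gives $f=0$, a contradiction. The subset is therefore closed as well.
\end{proof}

For $a>0$, let $J_l=\int_\R e^{ikx}s^aT^l\,dx$ and $I_a=J_0$. For real $k$, the number $I_a$ is a positive multiple of $|\Gamma((a+ik)/2)|^2$. Differentiating $s^aT^l$, we obtain
\begin{equation}\label{recurrence}
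(a+l)J_{l+1}=ikJ_l+lJ_{l-1}.
\end{equation}
In particular, $J_1=ikI_a/a$ and $I_{a+2}=(a^2+k^2)I_a/(a(a+1))$.

We now come to the main computation. Let $\sr$ be the bright wave with $q=0$. It has $\omega=1$ and
\[K=-ik_*,\qquad k_*=\frac{D^2}{pB^2}.\]
Let $\sa$ be a sound wave with $\omega=-1$ and $k=k_\pm$. We denote the corresponding solutions in the original variables by $f_\sr$ and $F_\sa$. Set
\[\cP=k^4+6k^2-3,\qquad\cQ=(k^2+1)(k^2+3).\]

\begin{proposition}\label{prop:FGR}
Consider a smooth curve of solitons with fixed speed that passes through a Manakov soliton, and denote derivatives along it by a dot. Then, with $\lambda=B^2(\dot\beta-2\dot\alpha)$,
\begin{equation}\label{FGR}
\langle f_\sr,\dot HF_\sa\rangle=-\frac{\kappa^3B^2KI_1}{24}\Big\{(\lambda-2\dot\alpha)\Big(1-\frac k{k_*}\Big)\cP+\lambda\cQ\Big\}.
\end{equation}
If $(\dot\alpha,\dot\beta)\neq(0,0)$, this is nonzero for at least one of $k=k_+$ and $k=k_-$.
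\end{proposition}

\begin{proof}
\emph{Step 1: the second--order solution.} Since $\omega=-1$ for $\sa$, we have
\[p_2=-\frac{1+k^2}{2k}\neq0,\qquad p_1p_2=\frac{1-k^4}{4k^2}.\]
We choose the potentials
\begin{align*}
\Omega_{\sa\sr}&=\Omega(\chi_\sa,\psi_\sr)=e^{-ip_2x+ip_2^2t}\Big(\frac i{p_2}-T\Big),\\
\Omega_{\sr\sa}&=\Omega(\chi_\sr,\psi_\sa)=-e^{ip_1x-ip_2^2t}s.
\end{align*}
For these choices the constants in \eqref{bilinear} vanish, because all the other terms oscillate in time. Define
\begin{align*}
\delta_{\sa\sr}\phi_j&=\psi_\sa\Omega_{\sa\sr}\tilde w_{\sr,j}+\psi_\sr\Omega_{\sr\sa}\tilde w_{\sa,j},\\
\delta_{\sa\sr}\bar\phi_j&=\chi_\sr\Omega_{\sa\sr}w_{\sa,j}+\chi_\sa\Omega_{\sr\sa}w_{\sr,j}.
\end{align*}
Expanding the product $\phi_j\bar\phi_j$, and then using \eqref{bilinear}, we find
\begin{align*}
\delta_{\sa\sr}|\phi_j|^2&=(w_{\sa,j}\Omega_{\sa\sr}\tilde w_{\sr,j}+w_{\sr,j}\Omega_{\sr\sa}\tilde w_{\sa,j})',\\
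\delta_{\sa\sr}V&=2(\psi_\sa\chi_\sr\Omega_{\sa\sr}+\psi_\sr\chi_\sa\Omega_{\sr\sa})'.
\end{align*}
Two applications of \eqref{product} give
\[\cS\,\delta_{\sa\sr}\phi_j=\delta_\sa V\,\delta_\sr\phi_j+\delta_\sr V\,\delta_\sa\phi_j+\delta_{\sa\sr}V\,\phi_j,\]
and the conjugate equation holds in the same way. Thus $\phi+\epsilon_1\delta_\sa\phi+\epsilon_2\delta_\sr\phi+\epsilon_1\epsilon_2\delta_{\sa\sr}\phi$ solves the system modulo $\epsilon_1^2$ and $\epsilon_2^2$.

In the original variables, the mixed term is a bounded, time--independent function $f_{\sa\sr}$ such that
\[J\big(Hf_{\sa\sr}+\cA'''(S)(f_\sr,F_\sa,\cdot)\big)=0.\]
The first two components of the bracket decay at infinity, so the bracket vanishes. Let $\dot\cA$ be the derivative of $\cA$ with respect to its parameters. Then $H\dot S=-\dot\cA'(S)$, and hence
\begin{align*}
\langle f_\sr,\dot HF_\sa\rangle&=\dot\cA''(S)(f_\sr,F_\sa)+\cA'''(S)(f_\sr,F_\sa,\dot S)\\
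&=\dot\cA''(S)(f_\sr,F_\sa)+\langle\dot\cA'(S),f_{\sa\sr}\rangle=\delta_{\sa\sr}\dot\cA.
\end{align*}
The unknown correction $\dot S$ has disappeared.

Put $N=|\phi_2|^2$ and $W=V+2N/B^2$, so that $W=0$ at the soliton. The term $\dot\mu M$ does not contribute, since $\delta_{\sa\sr}N$ is the derivative of a decaying function. Therefore
\begin{equation}\label{reduced}
\kappa^{-3}\langle f_\sr,\dot HF_\sa\rangle=\frac{\dot\alpha}2\,\delta_{\sa\sr}\!\int WN+\Big(\frac{\dot\beta-2\dot\alpha}4-\frac{\dot\alpha}{B^2}\Big)\delta_{\sa\sr}\!\int N^2.
\end{equation}

\emph{Step 2: the integrals.} Let $\Theta=1+p_1p_2-ikT$. Omitting time factors, the formulas above give
\begin{align*}
\delta_\sa N&=B^2(e^{ikx}s^2)', &\delta_\sa W&=2(e^{ikx}\Theta)',\\
\delta_\sr N&=-B^2(s(T+K))', &\delta_\sr W&=-2Ks',\\
\delta_{\sa\sr}N&=B^2\big(e^{ikx}s[(T-\tfrac i{p_2})(T+K)-s^2]\big)', &\delta_{\sa\sr}W&=2(K+ik)\big(e^{ikx}s(T-\tfrac i{p_2})\big)'.
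\end{align*}
Write $\mathbb E[h]=I_1^{-1}\int e^{ikx}h$ and
\[h_1=2s^3T\Big(T-\frac i{p_2}\Big),\qquad h_2=2s^3T\Big(T^2-s^2-\frac{iT}{p_2}\Big)+s^2(sT)''.\]
After one integration by parts,
\begin{align*}
\delta_{\sa\sr}\!\int N^2&=2B^4I_1\,\mathbb E\big[K(h_1+s^2s'')+h_2\big],\\
\delta_{\sa\sr}\!\int WN&=2B^2I_1\,\mathbb E\big[(K+ik)h_1+\Theta(sT)''+K\Theta s''+Ks^2s''\big].
\end{align*}
We have $s''=s-2s^3$ and $(sT)''=sT-6s^3T$. By \eqref{recurrence},
\[\mathbb E[s^3]=\frac{1+k^2}2,\qquad\mathbb E[s^5]=\frac{(1+k^2)(9+k^2)}{24},\qquad\mathbb E[s^aT]=\frac{ik}a\mathbb E[s^a].\]
Inserting the values of $p_2$ and $p_1p_2$, we get
\[\mathbb E[h_1]=-\frac{\cP}{12},\qquad\mathbb E[h_2]=-\frac{ik\cP}{12},\qquad\mathbb E[s^2s'']=\mathbb E[\Theta s'']=-\frac{\cQ}{12},\qquad\mathbb E[\Theta(sT)'']=0.\]
Consequently,
\begin{align*}
\delta_{\sa\sr}\!\int N^2&=-\frac{B^4I_1}6\big((K+ik)\cP+K\cQ\big),\\
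\delta_{\sa\sr}\!\int WN&=-\frac{B^2I_1}6\big((K+ik)\cP+2K\cQ\big).
\end{align*}
Together with \eqref{reduced}, this proves \eqref{FGR}.

\emph{Step 3: the two amplitudes cannot both vanish.} The linear map $(\dot\alpha,\dot\beta)\mapsto(\lambda-2\dot\alpha,\lambda)$ is invertible. So it suffices to show that $(1-k/k_*)\cP/\cQ$ takes different values at $k_+$ and $k_-$. By the symmetry $(p,k)\mapsto(-p,-k)$, we may assume that $p>0$. The numbers $k_\pm$ are the real roots of
\[\Xi(k)=k^4+2(D^2+B^2p^2)k^2-4pk-1.\]
We have
\[\Xi(k_*)=k_*^4+2D^2k_*^2+2D^2-1>0,\qquad\Xi(-k_+)=8pk_+>0,\qquad\Xi(-\tfrac12)>0.\]
Hence $k_+<k_*$ and $|k_-|<\min\{k_+,1/2\}$.

The function $h=\cP/\cQ=1-2(3-k^2)/\cQ$ is increasing in $k^2$ on $[0,3]$. It is at least $1$ for $k^2\geq3$, and negative for $k^2\leq1/4$. So $h(k_-)<\min\{0,h(k_+)\}$. Since $0<1-k_+/k_*<1<1-k_-/k_*$, we conclude that
\[\Big(1-\frac{k_-}{k_*}\Big)h(k_-)<h(k_-)<\min\{0,h(k_+)\}\leq\Big(1-\frac{k_+}{k_*}\Big)h(k_+).\qedhere\]
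\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:mancoer} and the implicit function theorem, the solitons \eqref{manakov} continue uniquely and smoothly in $(\alpha,\beta,c,\mu)$ near $\{(1,1)\}\times\mathcal K$, and they satisfy \eqref{C}. Hence they are orbitally stable. The failure of asymptotic stability for $(\alpha,\beta)=(1,1)$ is proved in the Appendix. By Theorem~\ref{thm:criterion}, it remains to exclude modes when $(\alpha,\beta)\neq(1,1)$.

Suppose that there are modes $f_n$ for parameters $(\alpha_n,\beta_n,c_n,\mu_n)$ such that $\tau_n=(\alpha_n-1,\beta_n-1)$ is nonzero and tends to zero. We may assume that $(c_n,\mu_n)\to(c,\mu)\in\mathcal K$ and that $\tau_n/|\tau_n|\to(\dot\alpha,\dot\beta)$. By Corollary~\ref{cor:modes} and Lemma~\ref{lem:manmodes}, after normalization and possibly conjugation, $[f_n-f_\sr]\to0$ and the frequencies $\omega_n$ tend to $\mu$.

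Let $H_n^0$ be the Hessian at the Manakov soliton with parameters $(c_n,\mu_n)$. Let $F_n$ be one of its two bounded sound waves of frequency $-\omega_n$. These waves depend continuously on the parameters, because the roots $k_\pm$ are simple. Lemma~\ref{lem:green} gives
\[\big\langle f_n,|\tau_n|^{-1}(H_n-H_n^0)F_n\big\rangle=0.\]
The second argument converges to $\dot HF_\sa$ as a localized function. Hence $\langle f_\sr,\dot HF_\sa\rangle=0$ for both $k=k_+$ and $k=k_-$. This contradicts Proposition~\ref{prop:FGR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Lemma~\ref{lem:small} and Theorem~\ref{thm:criterion}, it suffices to exclude modes. Suppose that $S_{c_n,m_n}$ has a mode $f_n$ of frequency $\omega_n$, where $m_n\to0$ and $c_n\to c\in\mathcal K$. By Corollary~\ref{cor:modes}, we may assume that $f_n$ converges to a mode $f$ of the degenerate soliton $S_{c,0}$, where the system decouples. By Lemma~\ref{lem:manmodes}, the dark components of $f$ vanish.

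We rescale $x$ by $\kappa$, so that $\ell$ becomes $-\partial_x^2+\nu^2-\nu(\nu+1)s^2$. This is the classical P\"oschl--Teller operator. Its generalized eigenfunctions with derivative in $L^2$ are
\[v_j=s^{\nu-j}C_j^{(\nu-j+1/2)}(T),\qquad0\leq j\leq\nu,\]
with eigenvalues $j(2\nu-j)$, where $C_j^{(\cdot)}$ is the Gegenbauer polynomial of degree $j$. Thus the rescaled frequency of $f$ is $\omega=\pm j(2\nu-j)$ for some integer $1\leq j\leq\nu$, and its component $\Re g$ is a nonzero multiple of $v_j$. We distinguish three cases.

\emph{Case 1: $\alpha<1$.} Then $\nu<1$, so there is no such $j$.

\emph{Case 2: $\alpha>1$.} Let $H_n^0$ be the Hessian at $S_{c_n,0}$. Let $F_n=(F_{n,1},F_{n,2},0)$ be a bounded sound wave of the dark soliton, with frequency $-\omega_n$. By \eqref{density} and Lemma~\ref{lem:small}, the first two components of $(H_n-H_n^0)F_n$ are $O(m_n)$, and the third is $-\alpha\sqrt{m_n}\,\tilde v_nF_{n,1}$. We apply Lemma~\ref{lem:green}, divide by $\sqrt{m_n}$ and pass to the limit. By \eqref{sound} and an integration by parts, the function
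\[\Gamma_j(k)=\int_\R e^{ikx}(v_0v_j)'\Big(T^2-ikT+\frac{\omega^2}{4k^2}-\frac{k^2}4\Big)dx\]
vanishes at both real roots $k_\pm$ of the quartic \eqref{quartic} for the frequency $-\omega$ and $B=0$.

Put $a=2\nu-j$. For $j=1$ we have $\omega^2=a^2$, and $v_0v_1$ is a multiple of $s^aT$. With the normalization $v_0v_1=s^aT$, the recurrence \eqref{recurrence} gives
\[\Gamma_1(k)=-\frac{(a-1)I_a}{4a(a+1)(a+3)}\Big((a+1)k^4+4(2a+1)k^2-a^2(a+5)\Big).\]
Here $a>1$. The bracket has only one positive root in the variable $k^2$, while $k_+^2\neq k_-^2$. So $j=1$ is impossible. This settles the range $1<\alpha<3$, in which $\nu<2$.

For general $j$, the function $(v_0v_j)'$ is $s^a$ times a polynomial in $T$ of degree $j+1$. By \eqref{recurrence}, $J_l/I_a$ is a polynomial in $k$ with leading term $(ik)^l/(a(a+1)\cdots(a+l-1))$. Therefore $k^2\Gamma_j/I_a$ is a polynomial. Its coefficient of degree $j+5$ is a nonzero multiple of
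\[1-(2\nu+2)+\frac{(2\nu+1)(2\nu+2)}4=\frac{(2\nu+1)(\nu-1)}2\neq0.\]
So $\Gamma_j$ has finitely many real zeros. Given the frequency, each of them solves \eqref{quartic} for at most one value of $p=-c/\sqrt{2-c^2}$. We let $\mathcal Z_\alpha$ be the finite set of speeds obtained in this way for $2\leq j\leq\nu$. Since $c\notin\mathcal Z_\alpha$, we have a contradiction.

\emph{Case 3: $\alpha=1$ and $\beta\neq1$.} Then $j=\nu=1$. Up to normalization and conjugation, $f$ is the limit of $f_\sr/(BK)$ as $B\to0$.

Let $H(m,\tilde\beta)$ be the Hessian at the solution given by Lemma~\ref{lem:small}. Then $H(m,m)$ is the Hessian at a Manakov soliton, with $m=2\kappa B^2$. Let $F$ be one of its bounded sound waves, with frequency close to $-\kappa^2$. The third component of $F$ is $B$ times a localized function that depends continuously on the parameters up to $m=0$. Moreover, $\partial_{\tilde\beta}\eta=O(m)$, and the off--diagonal entries of $H$ carry the factor $\sqrt m$. It follows that $m^{-1/2}\partial_{\tilde\beta}H\,F$ converges to a localized function $\Lambda$ as $(m,\tilde\beta)\to(0,0)$ and the frequency tends to $-\kappa^2$.

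We apply Lemma~\ref{lem:green} to $H(m_n,\beta m_n)$ and $H(m_n,m_n)$, and divide by $(\beta-1)m_n^{3/2}$. In the limit, $\langle f,\Lambda\rangle=0$. On the other hand, we can compute this number by letting $m\to0$ along the Manakov family. Formula \eqref{FGR}, with $\dot\alpha=0$ and $\dot\beta=1/m$, gives
\[\langle f,\Lambda\rangle=\lim_{m\to0}\Big(-\frac{\kappa^3B^3I_1}{24\,m^{3/2}}\Big)\Big\{\Big(1-\frac k{k_*}\Big)\cP+\cQ\Big\}.\]
Since $|k_*|\to\infty$, this is a nonzero multiple of $\cP+\cQ=2k^2(k^2+5)$, which is positive. This contradiction completes the proof.
\end{proof}

\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}
\renewcommand{\thesection}{\Alph{section}}

Bound states of two Manakov solitons are well known \cite{SK}. We check here that they come arbitrarily close to a single soliton in the energy space.

\begin{proposition}
For $\alpha=\beta=1$, no soliton \eqref{manakov} is asymptotically stable.
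\end{proposition}

\begin{proof}
We use the variables of Section~\ref{sec:manakov}. For small $\varepsilon>0$, let $z=z(-i\varepsilon)$ and $K'=-(z+iD^2p)/B^2$. Adding $\mathrm I_{-i\varepsilon}$ and the conjugate of $\mathrm{II}_{\overline{K'}}$, we obtain a triple with parameter $z$, in which
\[\psi=e^{\varepsilon x+i\varepsilon^2t}(T-\varepsilon)+se^{it},\qquad w_2=B(T+K')-Bse^{\varepsilon x-i(1-\varepsilon^2)t}.\]
As $\varepsilon\to0$, we have $K'\to ik_*$ and
\[\varsigma:=-2\Re z=2\varepsilon\Big(\frac{n_0}{p^2+\varepsilon^2}-2\Big)\simeq\varepsilon.\]
Let $\Delta=|w_1|^2+|w_2|^2-2|\psi|^2$. By \eqref{bilinear}, $\Delta/\varsigma$ is a potential $\Omega(\bar\psi,\psi)$. Hence
\[\Delta=B^2|K'-1|^2+\varsigma\int_{-\infty}^x|\psi|^2\simeq1+e^{2\varepsilon x},\]
uniformly in $x$, $t$ and $\varepsilon$.

Define $\tilde\phi_j=\phi_j-\varsigma\psi\bar w_j/\Delta$. A direct computation gives $\cS(\psi/\Delta)=-2(\log\Delta)''\psi/\Delta$. By \eqref{product}, it follows that $\cS\tilde\phi_j=-2(\log\Delta)''\tilde\phi_j$. Moreover $|\tilde\phi_j|^2=|\phi_j|^2-\varsigma(|w_j|^2/\Delta)'$, and therefore
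\[\sum_j\big(|\tilde\phi_j|^2-|\phi_j|^2\big)=-2(\log\Delta)''=-2\varsigma\big(|\psi|^2/\Delta\big)'.\]
Thus $(\tilde\phi_1,\tilde\phi_2)$ solves the Manakov system.

Take $t=0$. On each half--line, up to errors that are $O(e^{-|x|/2})$ together with their derivatives, $\psi$ and $e^{ipx}w_1$ are constant multiples of $e^{\varepsilon x}$, and $w_2$ is constant. The constants are bounded uniformly in $\varepsilon$. Consequently, $\psi\bar w_2/\Delta$ and its derivatives are $O(e^{-\varepsilon|x|})$. The functions $e^{-ipx}\psi\bar w_1/\Delta$ and $|\psi|^2/\Delta$ are bounded, and their derivatives are $O(e^{-\varepsilon|x|})$. Since $\varsigma\simeq\varepsilon$, the initial datum lies at distance $O(\varepsilon^{1/2})$ from the soliton in $X$.

Finally, $|\tilde\phi_2|$ is periodic in time, with period $2\pi/(1-\varepsilon^2)$. If the conclusion of Definition~\ref{def:stab} held, then along multiples of the period some translates of $|\tilde\phi_2(\cdot,0)|$ would converge locally uniformly to the rescaled profile $|v_+|\not\equiv0$. These translations would be bounded, so $|\tilde\phi_2(\cdot,0)|$ would itself be a translate of $|v_+|$. But $|\tilde\phi_2(x,0)|$ behaves like a nonzero multiple of $e^{\varepsilon x}$ as $x\to-\infty$, whereas $v_+=O(e^{-|x|/2})$ in these variables, because $\mu_+$ is close to $\mu$. This is a contradiction.
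\end{proof}

\end{document}
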